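\documentclass{amsart}

\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Complemented subspaces of nuclear K\"othe spaces need not have bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a nuclear Fr\'echet space $E$ with a basis, and a complemented subspace $Z$ of $E$ without one. This answers a question of Pe{\l}czy\'nski from 1970. In fact, no infinite-dimensional complemented subspace of $Z$ has even a finite-dimensional decomposition. The same space disproves Bessaga's conjecture: it contains a complemented basic sequence which is not quasi-equivalent to any subsequence of the basis. The construction resembles the mechanism which disconnects a function from its derivatives in Carleman-Sobolev classes with exponent $0<p<1$. Here it disconnects a projection from its trace.
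\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

This paper settles two old questions about bases in nuclear Fr\'echet spaces, by a method with an analogue in Sobolev spaces with small exponents. By the Dynin-Mityagin theorem, a nuclear Fr\'echet space with a basis is a K\"othe space, that is, a sequence space defined by countably many weighted $\ell^1$-seminorms (see \cite[Chapter~28]{MV}). Both questions ask how much of this structure is inherited by a complemented subspace.

In \cite{Pel} Pe{\l}czy\'nski asked whether every complemented subspace of a nuclear Fr\'echet space with a basis has a basis. Mityagin and Henkin \cite{MH} proved this for power series spaces of finite type, and Dubinsky and Vogt \cite{DV} for tame power series spaces of infinite type. Dronov and Kaplitskii \cite{DK} treat K\"othe spaces with a regular basis of class $(d_1)$, among them the space $s$ of rapidly decreasing sequences.

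In the negative direction, Mityagin and Zobin \cite{MZ} found nuclear Fr\'echet spaces without bases (see also \cite{DM}), and Dubinsky \cite{Dub} found some without the bounded approximation property. These examples do not come with a projection from a nuclear space with a basis, and those of Dubinsky cannot. The closest earlier result is due to Taskinen \cite{Tas}, who gave a counterexample in the wider class of Fr\'echet-Schwartz spaces. For Banach spaces a counterexample follows from the work of Szarek \cite{Sza}.

The second question concerns complemented subspaces which do have a basis. Bessaga \cite{Bes} conjectured that, up to scaling and reordering, such a basis is equivalent to a subsequence of the basis of the whole space. This is known under regularity or instability assumptions on the larger space, see \cite{Bes, NS}. As far as we know, both questions have remained open in general.

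Our construction resembles a phenomenon found by Douady and Peetre \cite{Peetre}. When $0<p<1$, a derivative can be crowded onto intervals so short that it is invisible in $L^p$, although it still carries the whole increment of the function. Behm and Wennman \cite[Section~3.3]{BW} achieve this for infinitely many norms at once, using an infinite convolution of box functions (see also \cite{HW}). The $n$-th box is taken so narrow that the $n$-th derivative, which lives on $2^n$ short intervals, becomes small. This enlarges the next derivative, which is repaired by the next box. The cost is thus handed from each norm to the following one and is never paid. In the completion, the function has lost contact with its derivatives.

In our setting the trace of a projection plays a role like that of the increment. We use two strictly triangular matrices $L$ and $R$, indexed by the dyadic rationals, for which a telescoping sum gives
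$$
(I-L)(I-R)=I.
$$
If the sum is stopped at denominator $2^N$, an error remains on the dyadic intervals of length $2^{-N}$. We choose weights in which this error disappears in the limit. Each new binary digit lowers one more norm and passes the cost to the next. In the resulting nuclear space $E$, the operator $P=I-(I-R)(I-L)$ is a projection of infinite rank whose diagonal is identically zero.

We prove two results about this space. The first concerns the range $Z$ of $P$. Whenever finite rank operators on $Z$ converge pointwise, their traces converge. The partial sum projections of a basis have traces $1,2,3,\ldots$, so $Z$ has no basis and Pe{\l}czy\'nski's question has a negative answer. The same argument excludes finite-dimensional decompositions, and applies to every infinite-dimensional complemented subspace of $Z$.

The second result is that Bessaga's conjecture fails in $E$. Moreover, $E$ and $E\oplus\K$, where $\K$ is the scalar field, are each isomorphic to a complemented subspace of the other without being isomorphic. Both results hold however strong a form of nuclearity is prescribed.

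No theorem from \cite{BW} is needed. Two ingredients have precedents. Triangular idempotents with zero diagonal occur on Hilbert space in Larson's work on nest algebras \cite{Lar}. Norms which change little over long ranges of the index, so as to defeat every modulus of equicontinuity, are familiar from \cite{MZ, DM}.

Section~1 fixes the notation, and Section~2 contains the construction. The two main results are proved in Section~3. In Section~4 we carry them over to non-archimedean fields, and Section~5 discusses what remains open.

\section{Preliminaries and definitions}

Until Section~4 the field $\K$ is $\R$ or $\mathbb{C}$, and $\N=\{1,2,\ldots\}$. Operators are linear and continuous. Bases are Schauder bases, which is no restriction in a Fr\'echet space. Of a basis or finite-dimensional decomposition of an infinite-dimensional space we only use the following fact: its partial sum operators are finite rank projections which converge pointwise to the identity, and whose ranks tend to infinity.

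Two bases $(x_n)$ and $(y_n)$ of Fr\'echet spaces are \emph{quasi-equivalent} if there are a permutation $\pi$ and non-zero scalars $c_n$ such that $x_n\mapsto c_ny_{\pi(n)}$ extends to an isomorphism of the spaces.

\begin{definition}
Let $D$ be the set of dyadic rationals in $(0,1)$. The \emph{generation} $|u|$ of $u\in D$ is the integer $j$ for which $2^ju$ is odd. An \emph{edge of generation $j$} is a pair $(s,t)$ of points of $D$ of the form
$$
s=i2^{-j},\qquad t=(i+1)2^{-j},
$$
with $i$ an integer. The set of all edges is denoted by $\E$.
\end{definition}

There are at most $2^j$ edges of generation $j$. One endpoint of such an edge has generation $j$, and the other has smaller generation. We list $D$ as $u_1,u_2,\ldots$ in order of non-decreasing generation.

\begin{definition}
Given positive numbers $a_k(u)$, $k\in\N$, $u\in D$, which are non-decreasing in $k$, the associated \emph{K\"othe space} is
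$$
E=\Big\{x\in\K^D:\ \norm{x}_k:=\sum_{u\in D}|x(u)|\,a_k(u)<\infty\ \text{ for all } k\Big\}.
$$
\end{definition}

This is a Fr\'echet space, and the unit vectors $e_u$ form an absolute basis. By the Grothendieck-Pietsch criterion \cite[Chapter~28]{MV}, it is nuclear if $\sum_u a_k(u)/a_{k+1}(u)<\infty$ for every $k$.

For an operator $T$ on $E$ we write $T(s,t)=(Te_t)(s)$. Then
$$
(ST)(s,t)=\sum_u S(s,u)T(u,t),
$$
with absolute convergence. If $\mathcal T$ is an equicontinuous family of operators, there are constants $C_k$ and integers $\phi(k)\geq k$ with $\norm{Tx}_k\leq C_k\norm{x}_{\phi(k)}$ for all $T\in\mathcal T$. In particular
\begin{equation}\label{entry}
|T(s,t)|\leq C_k\frac{a_{\phi(k)}(t)}{a_k(s)},\qquad T\in\mathcal T,\quad s,t\in D,\quad k\in\N .
\end{equation}
By the Banach-Steinhaus theorem, this applies to every pointwise convergent sequence of operators.

An operator of finite rank has the form $Qx=\sum_{i=1}^n f_i(x)x_i$ with continuous functionals $f_i$. Its \emph{trace} is $\tr Q=\sum_i f_i(x_i)$. For a projection this equals the rank.

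\begin{lemma}\label{trace}
If $T$ and $Q$ are operators on $E$ and $Q$ has finite rank, then
$$
\tr Q=\sum_s Q(s,s)\qquad\text{and}\qquad \tr (TQ)=\sum_s\sum_t T(s,t)\,Q(t,s).
$$
\end{lemma}

\begin{proof}
Expanding $x_i$ in the basis gives $f_i(x_i)=\sum_s f_i(e_s)x_i(s)$. Summation over $i$ yields the first formula, and the second is the first applied to $TQ$.
\end{proof}

\section{A projection with vanishing diagonal}

Throughout the rest of the paper we fix numbers $w_m$ such that
\begin{equation}\label{lacunary}
w_1\geq 4,\qquad w_{m+1}\geq w_m^{\,m+1}.
\end{equation}
They may grow as fast as we like. We write $w(u_m)=w_m$ and $W_j=\max\{w(u):|u|\leq j\}$. Since $W_j\geq4$, we have
\begin{equation}\label{summable}
\sum_{j\geq1}2^jW_j^{N-j}<\infty\qquad\text{for every } N .
\end{equation}

With the convention $e_0=0$, define the matrices $L$ and $R$ by
\begin{equation}\label{LR}
Le_t=e_{t-2^{-|t|}},\qquad Re_t=\sum_{j>|t|}e_{t-2^{-j}},\qquad t\in D.
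\end{equation}
Their entries are $0$ or $1$, and $L(s,t)=R(s,t)=0$ unless $(s,t)$ is an edge.

\begin{theorem}\label{construction}
There is a nuclear K\"othe space $E$, with $a_k(u_m)/a_{k+1}(u_m)\leq 1/w_m$ for all $k$ and $m$, on which $L$ and $R$ are continuous and satisfy $(I-L)(I-R)=I$. The operator
$$
P=I-(I-R)(I-L)=L+R-RL
$$
is a projection with $P(u,u)=0$ for all $u$. Its range $Z$ is infinite-dimensional, and $I-R$ is an isomorphism of $E$ onto its kernel.
\end{theorem}

The proof is given at the end of the section. The work lies in the weights, which must meet two demands. They must drop sharply along every edge, at the loss of one index $k$. At the same time, the weights of a given point may change substantially at only a bounded number of indices. We first build an integer-valued skeleton by counting binary digits.

Divide $\N$ into consecutive blocks
$$
J_1=\{1\},\quad J_2=\{2,3\},\quad J_3=\{4,5,6\},\quad\ldots,
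$$
where $J_n$ has $n$ elements. Let $n(j)$ be the number of the block containing $j$.

\begin{proposition}\label{levels}
There are integers $\nu_k(u)$, $k\in\N$, $u\in D$, with the following properties.
\begin{enumerate}
\item[(i)] $\nu_k(u)\leq\nu_{k+1}(u)$ for all $k$ and $u$.
\item[(ii)] $\nu_k(s)\leq\nu_{k+1}(t)$ for all $k$ and all edges $(s,t)$.
\item[(iii)] If $n=n(|u|)$, then $|\nu_k(u)|\geq n-1$ for all $k$, and $|\nu_k(u)|\leq n$ for $k\leq n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $r_m(u)$ be the number of ones which the terminating binary expansion of $u$ has at the positions in $J_m$, and put
$$
h_m(u)=\max\{r_m(u),\ m-r_m(1-u)\}.
$$
Adding $2^{-j}$ to a binary number turns one zero into a one, and possibly some ones into zeros. If $(s,t)$ is an edge of generation $j$, then $t=s+2^{-j}$ and $1-s=(1-t)+2^{-j}$. Hence $r_m(t)\leq r_m(s)+1$ and $r_m(1-s)\leq r_m(1-t)+1$, and so
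\begin{equation}\label{fronts}
r_m(t)\leq r_m(s)+1,\qquad h_m(t)\leq h_m(s)+1 .
\end{equation}
Now set
$$
\epsilon_m(k,u)=\begin{cases}-1,& k\leq r_m(u),\\ \phantom{-}0,& r_m(u)<k\leq h_m(u),\\ \phantom{-}1,& k>h_m(u).\end{cases}
$$
This is non-decreasing in $k$. For an edge $(s,t)$, it follows from \eqref{fronts} that $\epsilon_m(k+1,t)=-1$ implies $\epsilon_m(k,s)=-1$, and that $\epsilon_m(k,s)=1$ implies $\epsilon_m(k+1,t)=1$. Therefore
\begin{equation}\label{monotone}
\epsilon_m(k,u)\leq\epsilon_m(k+1,u),\qquad \epsilon_m(k,s)\leq\epsilon_m(k+1,t).
\end{equation}

Let $n=n(|u|)$. The binary digits of $u$ and $1-u$ are complementary before position $|u|$, and they vanish after it. For $m<n$ this gives $r_m(u)=h_m(u)$, while for $m>n$ it gives $r_m(u)=0$ and $h_m(u)=m$. Thus
\begin{equation}\label{support}
\epsilon_m(k,u)\neq0\ \text{ if } m<n,\qquad \epsilon_m(k,u)=0\ \text{ if } m>n \text{ and } m\geq k.
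\end{equation}

For a finitely supported sequence $\epsilon=(\epsilon_m)$ with values in $\{-1,0,1\}$, let $\nu(\epsilon)=m\epsilon_m$, where $m$ is the last index with $\epsilon_m\neq0$. Put $\nu(0)=0$. We claim that $\epsilon\leq\epsilon'$ entrywise implies $\nu(\epsilon)\leq\nu(\epsilon')$. We may assume that the sequences are not both zero. Let $m$ be the last index at which one of them is non-zero, so that both values lie in $[-m,m]$. Either $\epsilon'_m=1$ and $\nu(\epsilon')=m$, or $\epsilon_m=-1$ and $\nu(\epsilon)=-m$. The claim follows.

By \eqref{support} we may define $\nu_k(u)=\nu\big((\epsilon_m(k,u))_{m\geq 1}\big)$. Properties (i) and (ii) follow from \eqref{monotone} and the claim, and (iii) follows from \eqref{support}.
\end{proof}

To pass from the skeleton to the weights, we add the position of the point and stretch the result.

\begin{corollary}\label{weights}
There are positive numbers $b_k(u)$, non-decreasing in $k$, with the following properties.
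\begin{enumerate}
\item[(a)] For every edge $(s,t)$ of generation $j$ and every $k$,
$$
b_k(s)\leq W_j^{-j}\,b_{k+1}(t).
$$
\item[(b)] Let $\psi:\N\to\N$ satisfy $\psi(k)>k$. Then there is an $N$ such that, for all but finitely many $u\in D$, one can find $k$ with $2\leq k<\psi(k)\leq N$ and
$$
b_{k-1}(u)=b_k(u)=\cdots=b_{\psi(k)}(u).
$$
\end{enumerate}
\end{corollary}

\begin{proof}
For $\xi\in\R$ let
$$
f(\xi)=\max\{\,j2^j\log W_j:\ n(j)\leq|\xi|+3\,\},\qquad F(\xi)=\int_0^\xi f(\eta)\,d\eta .
$$
The maximum is taken over a finite non-empty set, and $F$ is increasing. Define
$$
b_k(u)=\exp F\big(\nu_k(u)+u\big).
$$
This is non-decreasing in $k$ by (i).

Let $(s,t)$ be an edge of generation $j$, and put $\xi=\nu_k(s)+s$ and $\xi'=\nu_{k+1}(t)+t$. By (ii) we have $\xi'-\xi\geq2^{-j}$. One endpoint of the edge has generation $j$, so by (iii) one of $\xi$ and $\xi'$ has modulus at least $n(j)-2$. Hence $[\xi,\xi']$ contains an interval of length $2^{-j}$ on which $f\geq j2^j\log W_j$. We obtain $F(\xi')-F(\xi)\geq j\log W_j$, which is (a).

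For (b), put $k_1=2$, $k_{i+1}=\psi(k_i)+1$ and $N=k_5$. All but finitely many $u$ satisfy $n:=n(|u|)\geq N$. For such $u$, the sequence $\nu_1(u),\ldots,\nu_N(u)$ is non-decreasing, and by (iii) its values lie in $\{-n,\,1-n,\,n-1,\,n\}$. It therefore increases at most three times. The four intervals
$$
[k_i-1,\psi(k_i)]=[k_i-1,k_{i+1}-1],\qquad i=1,\ldots,4,
$$
meet only at endpoints, so the sequence is constant on one of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{construction}]
Let $E$ be the K\"othe space with weights
\begin{equation}\label{ak}
a_k(u)=w(u)^k\,b_k(u).
\end{equation}
Then $a_k(u_m)/a_{k+1}(u_m)\leq1/w_m$, so $E$ is nuclear. For an edge $(s,t)$ of generation $j$, Corollary~\ref{weights}(a) gives
$$
a_k(s)\leq W_j^{k-j}b_{k+1}(t)\leq W_j^{k-j}a_{k+1}(t).
$$
If $T$ is $L$ or $R$, it follows that
$$
\norm{Tx}_k\leq\sum_{(s,t)\in\E}a_k(s)|x(t)|\leq\Big(\sum_{j\geq1}2^jW_j^{k-j}\Big)\norm{x}_{k+1}.
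$$
By \eqref{summable}, $L$ and $R$ are continuous, and the series in \eqref{LR} converges in $E$.

For $j>|t|$ the point $t-2^{-j}$ has generation $j$, so $Le_{t-2^{-j}}=e_{t-2^{-(j-1)}}$. Consequently
$$
LRe_t=\sum_{j\geq|t|}e_{t-2^{-j}}=Le_t+Re_t .
$$
Thus $LR=L+R$, that is, $(I-L)(I-R)=I$. It follows that $I-R$ is an isomorphism onto its range, and that $(I-R)(I-L)$ is a projection onto this range. Hence $P$ is a projection with
$$
\ker P=(I-R)E,\qquad Z=PE=\ker(I-L).
$$
The entries of $L$, $R$ and $RL$ at $(s,t)$ vanish unless $s<t$, so $P$ has zero diagonal.

Finally, for $t\in D$ let $z_t=Re_t+\sum_{i\geq1}L^ie_t$. The sum is finite because $L$ lowers the generation. From $LR=L+R$ we get $Lz_t=z_t$, so $z_t\in Z$. The support of $z_t$ has supremum $t$, and therefore these vectors are linearly independent.
\end{proof}

From now on, $E$ is the space given by \eqref{ak}, and $P$ and $Z$ are as in the theorem.

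\section{Negative results for $Z$ and $E$}

So far we have used only part (a) of Corollary~\ref{weights}. Part (b) says that, outside a finite set, every point has a range of indices on which the loss of indices in \eqref{entry} costs no more than a fixed power of $w(u)$. We now draw two consequences from this.

\subsection{Absence of bases in $Z$}

Our answer to Pe{\l}czy\'nski's question is the following.

\begin{theorem}\label{main}
If a sequence $(Q_n)$ of finite rank operators on $Z$ converges pointwise, then $(\tr Q_n)$ converges. Consequently, no infinite-dimensional complemented subspace of $Z$ has a basis or a finite-dimensional decomposition. In particular, $Z$ is a complemented subspace of the nuclear K\"othe space $E$ which has no basis.
\end{theorem}

The matrices $L$ and $R$ move mass along edges from right to left. The next proposition shows that no operator can move much of it back.

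\begin{proposition}\label{backward}
If $\mathcal T$ is an equicontinuous family of operators on $E$, then
$$
\sum_{(s,t)\in\E}\ \sup_{T\in\mathcal T}|T(t,s)|<\infty .
$$
\end{proposition}

\begin{proof}
Let $\phi$ and $C_k$ be as in \eqref{entry}. Apply Corollary~\ref{weights}(b) with $\psi(k)=\phi(k)+1$ to obtain $N$, and let $C=\max_{k\leq N}C_k$.

Consider an edge $(s,t)$ of generation $j$, and let $u$ be its endpoint of generation $j$. A point occurs in this way for at most two edges. So for all but finitely many edges there is a $k\geq2$ with $\phi(k)+1\leq N$ and
$$
b_{k-1}(u)=\cdots=b_{\phi(k)+1}(u).
$$
We combine this with Corollary~\ref{weights}(a). If $u=s$, then
$$
b_{\phi(k)}(s)=b_{k-1}(s)\leq W_j^{-j}b_k(t).
$$
If $u=t$, then
$$
b_{\phi(k)}(s)\leq W_j^{-j}b_{\phi(k)+1}(t)=W_j^{-j}b_k(t).
$$
In both cases $a_{\phi(k)}(s)\leq W_j^{N-j}a_k(t)$, and \eqref{entry} gives
$$
\sup_{T\in\mathcal T}|T(t,s)|\leq C_k\frac{a_{\phi(k)}(s)}{a_k(t)}\leq C\,W_j^{N-j}.
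$$
These bounds are summable over the edges by \eqref{summable}. Each of the finitely many remaining terms is finite by \eqref{entry}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Regard $T_n=Q_nP$ as an operator on $E$. It has finite rank, $\tr T_n=\tr Q_n$, and $T_n=PT_n=(L+R)T_n-R(LT_n)$. Since $L$ and $R$ are supported on edges, Lemma~\ref{trace} gives
\begin{equation}\label{formula}
\tr Q_n=\sum_{(s,t)\in\E}(L+R)(s,t)\,T_n(t,s)-\sum_{(s,t)\in\E}R(s,t)\,(LT_n)(t,s).
\end{equation}
The sequences $(T_n)$ and $(LT_n)$ converge pointwise on $E$. Hence each of their entries converges, and both sequences are equicontinuous. Proposition~\ref{backward} provides a summable majorant for each series in \eqref{formula}, independent of $n$. By dominated convergence, $(\tr Q_n)$ converges.

Now let $\Pi$ be a projection of $Z$ onto an infinite-dimensional subspace. Suppose that this subspace has a basis or a finite-dimensional decomposition, with partial sum projections $S_n$. Then $Q_n=S_n\Pi$ are finite rank projections on $Z$ which converge pointwise to $\Pi$. But $\tr Q_n=\operatorname{rank}S_n\to\infty$, a contradiction.
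\end{proof}

\begin{remark}
The space $Z$ does have the bounded approximation property. If $\Pi_n$ is the projection of $E$ onto the first $n$ coordinates, then the operators $P\Pi_n|_Z$ converge pointwise to the identity of $Z$. All of them have trace zero, since $P$ has zero diagonal.
\end{remark}

\subsection{Failure of Bessaga's conjecture}

By Theorem~\ref{construction} we have $E\cong E\oplus Z$, so there is room in $E$ for an extra basis vector. The canonical basis turns out to be too rigid to accommodate it.

\begin{theorem}\label{bessaga}
The space $E$ has a complemented subspace $Y\cong E\oplus\K$ with a basis which is not quasi-equivalent to any subsequence of $(e_{u_m})$. Moreover, $E$ and $E\oplus\K$ are not isomorphic, although each is isomorphic to a complemented subspace of the other.
\end{theorem}

The rigidity comes from the lacunarity in \eqref{lacunary}.

\begin{lemma}\label{cycles}
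For any operators $S$ and $T$ on $E$,
$$
\sum_{u\neq v}|S(u,v)\,T(v,u)|<\infty .
$$
\end{lemma}

\begin{proof}
Choose $\phi$ and $C_k$ so that \eqref{entry} holds for both operators, and put $\psi(k)=\phi(\phi(k)+1)$. Let $v=u_m$ and $u=u_{m'}$ with $m<m'$. For any $k$, and $l=\phi(k)+1$, we have $a_{\phi(k)}(u)/a_l(u)\leq1/w_{m'}$. Therefore
$$
|S(u,v)T(v,u)|\leq C_l\frac{a_{\phi(l)}(v)}{a_l(u)}\cdot C_k\frac{a_{\phi(k)}(u)}{a_k(v)}\leq\frac{C_kC_l}{w_{m'}}\cdot\frac{a_{\psi(k)}(v)}{a_k(v)} .
$$
By Corollary~\ref{weights}(b) there is an $N$ such that, for all but finitely many $v$, we can choose $k$ with $k<l\leq\psi(k)\leq N$ and $b_{\psi(k)}(v)=b_k(v)$. The last quotient is then at most $w_m^N$. For the finitely many other $v$ we take $k=1$ and enlarge the constant. Thus
$$
|S(u,v)T(v,u)|\leq C\,\frac{w_m^N}{w_{m'}},
$$
with $C$ independent of $m$ and $m'$. By \eqref{lacunary},
$$
\sum_m\sum_{m'>m}\frac{w_m^N}{w_{m'}}\leq2\sum_m w_m^{N-m-1}<\infty .
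$$
The pairs with $m>m'$ are treated by interchanging $S$ and $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bessaga}]
Choose $z\in Z$ and $v_0\in D$ with $z(v_0)=1$. The operator
$$
x\mapsto(I-P)x+(Px)(v_0)\,z
$$
is a projection of $E$ onto $Y=(I-R)E\oplus\K z$. Since $I-R$ is an isomorphism onto its range, $Y\cong E\oplus\K$. The vector $y_*=z$ together with the vectors $y_u=(I-R)e_u$, $u\in D$, forms a basis of $Y$.

Suppose that this basis is quasi-equivalent to a subsequence of $(e_{u_m})$. Then there are an injection $\pi:D\cup\{*\}\to D$, non-zero scalars $c_u$, and an isomorphism $\Phi$ of $Y$ onto the closed span of the vectors $e_{\pi(u)}$, such that $\Phi y_u=c_ue_{\pi(u)}$. Let $\Pi$ be the coordinate projection of $E$ onto this span, and put
$$
S=\Phi(I-R),\qquad T=(I-L)\Phi^{-1}\Pi .
$$
For $u\in D$ we have $Se_u=c_ue_{\pi(u)}$ and $Te_{\pi(u)}=c_u^{-1}e_u$. Hence $S(\pi(u),u)\,T(u,\pi(u))=1$, and by Lemma~\ref{cycles} the set
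$$
D_1=\{u\in D:\pi(u)\neq u\}
$$
is finite. Since $\pi$ is injective and fixes every point of $D\setminus D_1$, it maps $D_1\cup\{*\}$ injectively into $D_1$. This is impossible.

Clearly $E$ is complemented in $E\oplus\K$. Suppose that the two spaces are isomorphic. Then there are operators $S$ and $T$ on $E$ with $TS=I$ and $ST=I-Q$, where $Q$ is a projection of rank one. Thus $Q=TS-ST$, and Lemma~\ref{trace} gives
$$
1=\tr Q=\sum_u\sum_{v\neq u}\big(T(u,v)S(v,u)-S(u,v)T(v,u)\big),
$$
since the terms with $v=u$ cancel. By Lemma~\ref{cycles}, both parts of the double sum converge absolutely. They are exchanged by swapping $u$ and $v$, so the sum is zero. This is a contradiction.
\end{proof}

\section{An extension to non-archimedean fields}

The matrices $L$ and $R$ have integer entries, and the scalars have entered the estimates only through their absolute values. So let $\K$ now be any field which is complete with respect to a non-trivial non-archimedean absolute value. Define $E$ by the same weights and norms as before. Since
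$$
\sup_u|x(u)|a_k(u)\leq\norm{x}_k\leq\Big(\sum_m w_m^{-1}\Big)\sup_u|x(u)|a_{k+1}(u),
$$
its topology is also given by ultrametric norms. Thus $E$ is a Fr\'echet space over $\K$ in the usual sense, with Schauder basis $(e_u)$.

\begin{theorem}
Over such a field, $Z$ is an infinite-dimensional complemented subspace of $E$, and no infinite-dimensional complemented subspace of $Z$ has a Schauder basis. Theorem~\ref{bessaga} also remains true.
\end{theorem}

\begin{proof}
The Banach-Steinhaus theorem holds by Baire's theorem, and equicontinuity yields \eqref{entry} because the absolute value is non-trivial. Finite-dimensional subspaces carry their usual topology because $\K$ is complete, so Lemma~\ref{trace} holds as well. The proofs of Theorems~\ref{construction} and~\ref{bessaga}, and of the first assertion of Theorem~\ref{main}, then apply word for word.

Only the last step in the proof of Theorem~\ref{main} needs a change, since the integers are now bounded in $\K$. The projections $Q_n=S_n\Pi$ coming from a Schauder basis satisfy $\tr Q_{n+1}-\tr Q_n=1$ for all $n$. So their traces still fail to converge.
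\end{proof}

\section{Conclusions and conjectures}

In the Carleman-Sobolev classes of \cite{BW}, a function can lose contact with its derivatives because the link between them is pushed to scales which none of the norms detects. A similar mechanism gives a nuclear K\"othe space in which a projection of infinite rank has no diagonal. The trace of a finite rank operator on its range is then computed from off-diagonal entries alone, by \eqref{formula}, and these are too small for a basis to exist. This answers Pe{\l}czy\'nski's question in the negative, and the same projection disproves Bessaga's conjecture.

Our weights are very irregular, since the indices at which they jump depend on the binary digits of the point. Recall that a basis is \emph{regular} if the norms can be chosen so that the quotient of consecutive weights is monotone along the basis. We expect that some irregularity is unavoidable, which would extend \cite{MH, DK}. We have no proof of this.

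\begin{conjecture}
Every complemented subspace of a nuclear Fr\'echet space with a regular basis has a basis.
\end{conjecture}

We have also not decided the quasi-equivalence problem, which asks whether any two bases of a nuclear Fr\'echet space are quasi-equivalent. Theorem~\ref{bessaga} shows that a positive answer cannot be reached by way of Bessaga's conjecture. It does not give a counterexample, because $E$ and $E\oplus\K$ are not isomorphic. The following is therefore only a guess.

\begin{conjecture}
There is a nuclear Fr\'echet space with two bases which are not quasi-equivalent.
\end{conjecture}

\end{document}
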